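\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\def\alabel{\upshape({\itshape \alph*\,})}
\def\rmlabel{\upshape({\itshape \roman*\,})}
\let\eps=\varepsilon
\let\sm=\smallsetminus
\let\vn=\varnothing
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\om}{\omega_{\mu\nu}}
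\newcommand{\ve}{\Upsilon_i^{\mu\nu}}

\begin{document}
\title{Andr\'asfai's conjecture and its extremal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05C35.}
\keywords{Ramsey-Tur\'an theory, triangle-free graphs, Andr\'asfai graphs, Vega graphs.}

\begin{abstract}
Let $\ex(n,s)$ be the largest size of a triangle-free graph with $n$ vertices and
independence number at most $s$. We prove that for all integers $n$ and $s$ with
$n/3<s<n/2$,
\[
 \ex(n,s)=\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2\,,
\]
where $k=\lceil s/(3s-n)\rceil$. This settles a conjecture of Andr\'asfai from 1962.
We also determine all extremal graphs. As conjectured by \L uczak, Polcyn, and Reiher,
they are certain explicit blow-ups of Andr\'asfai and Vega graphs.
\end{abstract}

\maketitle

\section{Introduction}

By Mantel's theorem~\cite{M}, the densest triangle-free graphs are bipartite, and so they
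have independent sets containing half of their vertices. Ramsey-Tur\'an theory
(see~\cite{SS} for a survey) asks how many edges are lost when such large independent sets
are forbidden. For triangles the quantity to be determined is
\[
 \ex(n,s)=\max\{e(G)\colon v(G)=n,\ K_3\not\subseteq G,\ \alpha(G)\le s\}\,,
\]
and we call the graphs attaining this maximum \emph{extremal} for $(n,s)$.

Mantel's theorem covers the range $s\ge n/2$. Since neighbourhoods in triangle-free graphs
are independent, one always has $\ex(n,s)\le ns/2$, and constructions of Brandt~\cite{B10}
match this bound up to $o(n^2)$ when $s\le n/3$. For the range in between,
Andr\'asfai~\cite{A} conjectured in 1962 that $\ex(n,s)$ is attained by blow-ups of the
graphs now named after him. \L uczak, Polcyn, and Reiher~\cite{LPR1,Vega} gave his
conjecture the explicit form $\ex(n,s)=\min_k g_k(n,s)$, where
\[
 g_k(n,s)=\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2\,.
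\]
Equivalently, $\ex(n,s)=g_k(n,s)$ should hold whenever $k\ge 2$ and
\begin{equation}\label{eq:range}
 \frac{k}{3k-1}n\le s<\frac{k-1}{3k-4}n\,.
\end{equation}

The case $k=2$ is due to Andr\'asfai~\cite{A}. \L uczak, Polcyn, and Reiher proved the
cases $k=3$ in~\cite{LPR1} and $k=4$ in~\cite{LPR3}. For general $k$ they obtained the
formula in~\cite{Vega} under the additional assumption that $s/n$ exceeds $k/(3k-1)$ by at
most $(600k^6)^{-1}$. In~\cite{SBT} they announced a plan to resolve the whole conjecture
in a later article, but to our knowledge no proof has appeared. Our first result
establishes the formula in full.

\begin{theorem}\label{thm:main}
If the positive integers $n$, $s$, and $k\ge 2$ satisfy~\eqref{eq:range}, then
\[
 \ex(n,s)=g_k(n,s)=\min_{\ell\ge 1} g_\ell(n,s)\,.
\]
\end{theorem}

The intervals~\eqref{eq:range} partition $(n/3,n/2)$. Together with the results of Mantel
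and Brandt, Theorem~\ref{thm:main} therefore determines the Ramsey-Tur\'an density of the
triangle for every value of $s/n$.

A stronger conjecture~\cite[Conjecture~5.4]{Vega} predicts that every extremal graph belongs
to one of two explicit families: a family $\cG^n_k(s)$ of blow-ups of Andr\'asfai graphs,
or a family $\cH^n_k(s)$ of blow-ups of Vega graphs (see Definition~\ref{dfn:fam}).
The structure of the extremal graphs was previously known for $k\le 3$ (see~\cite{A,LPR1})
and in the short intervals treated in~\cite{Vega}. We prove this conjecture as well.

\begin{theorem}\label{thm:ext}
If the positive integers $n$, $s$, and $k\ge 2$ satisfy~\eqref{eq:range}, then a graph is
extremal for $(n,s)$ if and only if it is isomorphic to a member of
$\cG^n_k(s)\cup\cH^n_k(s)$.
\end{theorem}

Both proofs use the \emph{fortress}, an auxiliary graph introduced in~\cite{LPR3} whose
vertices are the largest independent sets and whose edges are the disjoint pairs. The idea
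of studying it by attaching new vertices to large independent sets also comes
from~\cite{LPR3}, and the plan of applying a Brandt-Thomass\'e type theorem to an auxiliary
graph is stated in~\cite{SBT}. The obstacle mentioned there is that this graph can have
vertices of small degree.

We overcome this obstacle by using the minimax theorem to put weights on the fortress of a
nearly worst counterexample, in such a way that every neighbourhood carries more than a
third of the total weight. With the help of a lemma of Hajnal~\cite{Haj} we then show that
the weighted fortress is almost regular, and that it stays so when it is extended to a
maximal triangle-free graph. By the theorem of Brandt and Thomass\'e~\cite{BT} its relative
degree has to be close to a number of the form $\ell/(3\ell-1)$. For a counterexample,
however, the relative degree lies well between two consecutive such numbers. For
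Theorem~\ref{thm:ext} we use the same weights to deform an extremal graph into a regular
weighted graph. This shows that it is a blow-up of an Andr\'asfai or Vega graph, and the
optimal blow-ups of those graphs were found in~\cite{Vega}.

The article is organised as follows. Section~\ref{sec:weights} translates the problem into
the language of weighted graphs, and Section~\ref{sec:AV} collects what we need about
Andr\'asfai and Vega graphs. The weighted fortress is analysed in Section~\ref{sec:fort}.
Both theorems are proved in Section~\ref{sec:proofs}.

\section{Weighted graphs}\label{sec:weights}

All graphs are finite. A \emph{weighting} of a graph $G=(V,E)$ is a function
$h\colon V\to\RR_{\ge0}$, and for $A\subseteq V$ we write $h(A)=\sum_{v\in A}h(v)$. The
formula
\[
 \langle h,h'\rangle=\sum_{v\in V}h(v)\,h'(N(v))
\]
defines a symmetric bilinear form on $\RR^V$. If $h$ is an integer-valued weighting, the
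\emph{blow-up} $G(h)$ has a class of $h(v)$ vertices for every $v\in V$, two vertices being
adjacent when their classes correspond to adjacent vertices of $G$. It has $h(V)$ vertices
and $\frac12\langle h,h\rangle$ edges, and its independence number is the largest weight of
an independent set of $G$. A blow-up without empty classes is called \emph{proper}.

\begin{dfn}
A \emph{configuration} is a triple $(G,h,s)$ consisting of a triangle-free graph $G=(V,E)$,
a weighting $h$ of $G$, and a real number $s$ such that $h(I)\le s$ for every independent
set $I$. Its \emph{order} is $n=h(V)$. The \emph{deficit} of a vertex $v$ is
$\df(v)=s-h(N(v))$, and the \emph{total deficit} is
\[
 D=\sum_{v\in V}h(v)\df(v)=ns-\langle h,h\rangle\,.
\]
\end{dfn}

Deficits are nonnegative, because neighbourhoods are independent. Once an integer $k\ge2$
is given, we associate with $n$ and $s$ the numbers
\[
 t=(k-1)n-(3k-4)s\quad\text{and}\quad\lambda=(3k-1)s-kn\,.
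\]
They satisfy
\begin{equation}\label{eq:ns}
 n=(3k-1)t+(3k-4)\lambda\,,\qquad s=kt+(k-1)\lambda\,,\qquad 3s-n=t+\lambda\,,
\end{equation}
and~\eqref{eq:range} says that $t>0$ and $\lambda\ge0$. Moreover $2g_k(n,s)=ns-t\lambda$,
so that
\begin{equation}\label{eq:excess}
 \langle h,h\rangle-2g_k(n,s)=t\lambda-D
\end{equation}
holds for every configuration. Thus our main task is to prove $D\ge t\lambda$.

For $\eps\ge0$, a set $X\subseteq V$ is \emph{$\eps$-tight} if it is independent and
$h(X)\ge s-\eps$. For $\eps=0$ we just say \emph{tight}. The next statement is a weighted
and approximate form of Hajnal's lemma~\cite{Haj} on maximum independent sets, and the
usual proof carries over.

\begin{lemma}\label{lem:hajnal}
Let $Y_1,\dots,Y_m$, where $m\ge1$, be $\eps$-tight sets in a configuration $(G,h,s)$ of
order $n$. Put $B=Y_1\cap\dots\cap Y_m$ and $U=Y_1\cup\dots\cup Y_m$.
\begin{enumerate}[label=\alabel]
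\item\label{it:Ha} Every $\eps$-tight set $Z$ satisfies $h(B\sm Z)\le h(Z\sm U)+\eps$.
\item\label{it:Hb} If some $\eps$-tight set is disjoint from $U$, then
 $h(B)\ge 3s-n-(m+2)\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex of $B$ and a vertex of $U$ always lie in a common set $Y_j$, so they are not
adjacent. Hence $(B\sm Z)\cup(Z\cap U)$ is independent and
\[
 h(B\sm Z)+h(Z\cap U)\le s\le h(Z)+\eps\,,
\]
which gives~\ref{it:Ha}. In other words, appending an $\eps$-tight set to the list
$Y_1,\dots,Y_m$ decreases $h(B)+h(U)$ by at most $\eps$. For $m=1$ this sum is at least
$2s-2\eps$, so by induction $h(B)+h(U)\ge 2s-(m+1)\eps$. Under the assumption
of~\ref{it:Hb} we also have $h(U)\le n-s+\eps$, and the result follows.
\end{proof}

\section{Andr\'asfai graphs, Vega graphs, and their blow-ups}\label{sec:AV}

\subsection{Definitions}
We use the notation of~\cite{Vega}. For $k\ge1$ the \emph{Andr\'asfai graph} $\Gamma_k$ has
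vertices $v_0,\dots,v_{3k-2}$, with indices read modulo $3k-1$, and neighbourhoods
$N(v_j)=\{v_{j+k},\dots,v_{j+2k-1}\}$. Each of its independent sets lies in a neighbourhood,
so $\alpha(\Gamma_k)=k$. For $k\ge2$ one has
$\Gamma_k-\{v_0,v_k,v_{2k}\}\cong\Gamma_{k-1}$ (see~\cite[Fact~3.1]{Vega} and its proof).

Now let $i\ge2$. Colour the vertices $v_0,\dots,v_{i-1}$ of $\Gamma_i$ red, the vertices
$v_i,\dots,v_{2i-1}$ green, and the remaining $i-1$ vertices blue. Add a hexagon $avcubw$ in
which $a,u$ are red, $b,v$ are green, and $c,w$ are blue, and join each of its vertices to
all vertices of $\Gamma_i$ of the same colour. Finally, add two vertices $x$, $y$ with
$N(x)=\{a,b,c,y\}$ and $N(y)=\{u,v,w,x\}$. Call the resulting triangle-free graph
$\Upsilon_i$. For $\mu,\nu\in\{0,1\}$ the \emph{Vega graph} $\ve$ of Brandt and
Pisanski~\cite{BP} arises from $\Upsilon_i$ by deleting $y$ if $\mu=1$ and deleting
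$v_{2i-1}$ if $\nu=1$.

We say that $\Gamma_k$ has \emph{rank} $k$ and that $\ve$ has \emph{rank} $9i-6-\mu-\nu$.
Define a weighting $\om$ of $\Upsilon_i$ by
\[
\begin{array}{lll}
 a\mapsto 3i-2\,, & b\mapsto 3i-2-\nu\,, & c\mapsto 3i-3\,,\\
 u\mapsto 3i-2-\mu\,,\quad & v\mapsto 3i-2-\mu-\nu\,,\quad & w\mapsto 3i-3-\mu\,,\\
 v_0\mapsto 1+\nu\,, & v_{i-1}\mapsto 3-\nu\,, & v_{2i-1}\mapsto 1-\nu\,,\\
 x\mapsto 1+\mu\,, & y\mapsto 1-\mu\,, & v_j\mapsto 3\ \text{ for all other } j\,.
\end{array}
\]
Its support is $V(\ve)$. If $k$ denotes the rank of $\ve$, then (see~\cite[\S4.1]{Vega})
\begin{equation}\label{eq:omega}
 \om(V(\Upsilon_i))=3k-1\quad\text{and}\quad
 \om(N(z))=\begin{cases}k&\text{if } z\in V(\ve),\\
 k-1&\text{if } z\in V(\Upsilon_i)\sm V(\ve).\end{cases}
\end{equation}

\begin{fact}\label{fact:alpha}
Every independent set $S$ of $\Upsilon_i$ satisfies $\om(S)\le 9i-6-\mu-\nu$.
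\end{fact}

\begin{proof}
By~\eqref{eq:omega} this is clear if $S$ lies in a neighbourhood. Suppose first that $S$
contains two hexagon vertices of different colours. Then it misses one of the sets
$\{u,v,w,x\}$ and $\{a,b,c,y\}$, say the former. So either $S\subseteq N(x)$, or $S$ lies in
the neighbourhood of the vertex of $\{u,v,w\}$ that has the third colour.

Suppose next that $S$ contains both hexagon vertices of one colour. Then the rest of~$S$ is
an independent set of $\Gamma_i$ avoiding this colour. The avoided arc has at least $i-1$
vertices, so the rest of $S$ lies in an arc $N_{\Gamma_i}(v_j)$ which avoids it as well.
Either $v_j$ has the avoided colour and $S\subseteq N(v_j)$, or this colour is blue and
$j\in\{0,2i-1\}$. In the latter case $\om(S)\le(6i-6-\mu)+(3i-2)$, which is small enough.

Finally, if $S$ contains at most one hexagon vertex, then its part outside $\Gamma_i$ weighs
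at most $3i-1$ and its part inside $\Gamma_i$ at most $3i$. This suffices unless $i=2$ and
$\mu=\nu=1$. In that case $v_0,\dots,v_4$ have the weights $2,2,3,0,3$, and
$\om(S)\le5+5$.
\end{proof}

\subsection{The extremal blow-ups}
In terms of $t$ and $\lambda$, the families in~\cite[Definitions~3.4 and~4.3]{Vega} take the
following form.

\begin{dfn}\label{dfn:fam}
Let the integers $n$, $s$, and $k\ge2$ satisfy~\eqref{eq:range}. The family $\cG^n_k(s)$
consists of the blow-ups $\Gamma_k(h)$ with
\[
 h(v_0)=h(v_k)=t\,,\qquad h(v_{2k-1})=t+\lambda_1\,,\qquad h(v_{2k})=t+\lambda_2\,,
\]
and $h(v_j)=t+\lambda$ for all other $j$, where $\lambda_1,\lambda_2$ are nonnegative
integers with sum~$\lambda$. The family $\cH^n_k(s)$ consists of the following blow-ups of
the Vega graphs of rank $k$.
\begin{enumerate}[label=\alabel]
\item If $\lambda=0$, the graphs $\ve(t\om)$.
\item If $\lambda>0$, the graphs $\Upsilon_i^{0\nu}(t\omega_{0\nu}+\lambda\omega_{1\nu})$
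 and $\Upsilon_i^{\mu0}(t\omega_{\mu0}+\lambda\omega_{\mu1})$.
\end{enumerate}
\end{dfn}

The second family may be empty, but the first never is. We check that both have the
intended parameters.

\begin{fact}\label{fact:lower}
Every $H\in\cG^n_k(s)\cup\cH^n_k(s)$ is a triangle-free graph with $n$ vertices,
$\alpha(H)\le s$, and $e(H)=g_k(n,s)$.
\end{fact}

\begin{proof}
For $H\in\cG^n_k(s)$ the weighting is $t+\lambda_1\chi_1+\lambda_2\chi_2$, where $\chi_1$ and
$\chi_2$ are the indicator functions of the complements of $\{v_0,v_k,v_{2k}\}$ and
$\{v_{-k},v_0,v_k\}$. Both complements induce copies of $\Gamma_{k-1}$, so~\eqref{eq:ns}
yields $v(H)=n$ and $\alpha(H)\le s$. Every vertex of $\Gamma_k$ has exactly one neighbour
in $\{v_0,v_k,v_{2k}\}$, except for $v_k$, which has two. The same holds for the other
triple, with $v_0$ as the exception. Hence $\df(v_k)=\lambda_1$, $\df(v_0)=\lambda_2$, and
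all other deficits vanish.

For $H\in\cH^n_k(s)$ we get $v(H)=n$ and $\alpha(H)\le s$
from~\eqref{eq:ns},~\eqref{eq:omega}, and Fact~\ref{fact:alpha}. If $\lambda=0$, all
deficits vanish. Otherwise~\eqref{eq:omega} shows that exactly one vertex, namely $y$ or
$v_{2i-1}$, has a positive deficit. Its weight is $t$ and its deficit is $\lambda$.

So $D=t\lambda$ in all cases, and~\eqref{eq:excess} gives $e(H)=g_k(n,s)$.
\end{proof}

The following converse is~\cite[Lemmas~3.5 and~4.4]{Vega}. It is needed only in the last
step of the proof of Theorem~\ref{thm:ext}.

\begin{lemma}[\L uczak, Polcyn, and Reiher]\label{lem:LPR}
Let $n$, $s$, and $k\ge2$ satisfy~\eqref{eq:range}, and let $H$ be an $n$-vertex blow-up,
not necessarily proper, of an Andr\'asfai or Vega graph of rank $k$. If $\alpha(H)\le s$ and
$e(H)=g_k(n,s)$, then $H$ is isomorphic to a member of $\cG^n_k(s)\cup\cH^n_k(s)$.
\end{lemma}

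\subsection{The Brandt-Thomass\'e theorem}
A triangle-free graph is \emph{maximal} if any two non-adjacent vertices have a common
neighbour. The next result is from~\cite{BT}; it also follows from~\cite[Theorem~1.2]{SBT}.

\begin{theorem}[Brandt and Thomass\'e]\label{thm:BT}
A maximal triangle-free graph $H$ with $\delta(H)>v(H)/3$ is a proper blow-up of an
Andr\'asfai or Vega graph.
\end{theorem}

We shall apply it to weighted graphs in which some weights may vanish.

\begin{lemma}\label{lem:BT}
Let $h$ be a weighting of a nonempty maximal triangle-free graph $F=(V,E)$ such that
$h(N(z))>h(V)/3$ for all $z\in V$. Then $F$ is a blow-up of an Andr\'asfai or Vega graph
whose rank $\ell$ satisfies
\[
 \min_{z\in V}h(N(z))\le\frac{\ell}{3\ell-1}h(V)\le\max_{z\in V}h(N(z))\,.
\]
\end{lemma}

\begin{proof}
Perturbing and scaling $h$ we obtain a weighting $h'$ with positive integer values that
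satisfies the same strict inequalities. As $F$ has no isolated vertices, $H=F(h')$ is
maximal triangle-free. By Theorem~\ref{thm:BT} it is a proper blow-up of an Andr\'asfai or
Vega graph $T$, say of rank $\ell$. Its induced subgraph $F$ is then a blow-up of $T$, too.

The graph $T$ has a weighting of total weight $3\ell-1$ in which every neighbourhood weighs
$\ell$, namely the constant $1$ or $\om$. Spread the weight of each vertex of $T$ evenly
over its class in $H$, and then give each vertex of $F$ the total weight of its own class in
$H$. This yields a weighting $\omega$ of $F$ with $\omega(V)=3\ell-1$ and $\omega(N(z))=\ell$
for all $z\in V$. The inequalities now follow from
\[
 \ell\,h(V)=\langle h,\omega\rangle=\sum_{z\in V}\omega(z)\,h(N(z))\,.\qedhere
\]
\end{proof}

\section{Fortresses and their weightings}\label{sec:fort}

\subsection{Definitions and main results}
Fix an integer $k\ge2$. Let $\kappa$ be the least nonnegative real number such that
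$t\lambda-D\le\kappa$ for all configurations with $3s-n=1$. Since $t+\lambda=1$ and $D\ge0$
for these configurations, $\kappa$ exists and is at most $1/4$. We shall eventually prove
$\kappa=0$. Consider the quadratic form
\[
 q(n,s)=2g_k(n,s)+\kappa(3s-n)^2\,.
\]

\begin{fact}\label{fact:q}
Every configuration $(G,h,s)$ of order $n$ satisfies $\langle h,h\rangle\le q(n,s)$.
\end{fact}

\begin{proof}
If $t\lambda\le0$, this follows from~\eqref{eq:excess}. Otherwise $t$ and $\lambda$ have the
same sign, which is positive by~\eqref{eq:ns} and $n\ge0$. So $3s-n>0$, and after dividing
$h$ and $s$ by $3s-n$ we can use~\eqref{eq:excess} and the definition of $\kappa$.
\end{proof}

The graphs in our configurations can be arbitrarily large, so it is not clear in advance
that the value $\kappa$ is attained. For this reason we work with approximations.

\begin{dfn}
For $\zeta,\eps>0$, a configuration is \emph{$(\zeta,\eps)$-optimal} if
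\[
 3s-n=1\,,\qquad t,\lambda\ge\zeta\,,\qquad\text{and}\qquad t\lambda-D\ge\kappa-\eps^2\,.
\]
\end{dfn}

For the rest of this section, $(G,h,s)$ is a $(\zeta,\eps)$-optimal configuration with
vertex set~$V$, and $\eps$ is sufficiently small in terms of $k$ and $\zeta$. \emph{All
constants implied by the $O$-notation depend only on $k$ and $\zeta$}, and in particular
not on $G$. Put
\begin{equation}\label{eq:sM}
 \sigma=(k-1)\lambda+\kappa\quad\text{and}\quad M=(3k-4)\lambda+3\kappa\,,
 \quad\text{so that}\quad 3\sigma-M=\lambda\,.
\end{equation}
The numbers $n$, $s$, $t$, $\lambda$, $\sigma$, and $M$ all lie in $[\zeta,3k]$.
Differentiating $q=ns-t\lambda+\kappa(3s-n)^2$ and using~\eqref{eq:ns} we find that at our
point $(n,s)$
\begin{equation}\label{eq:grad}
 \frac{\partial q}{\partial n}=2kt-2\kappa=2(s-\sigma)
 \quad\text{and}\quad
 \frac{\partial q}{\partial s}=2M\,.
\end{equation}
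As $q$ is a quadratic form, this implies $q(n,s)=(s-\sigma)n+Ms$. So by~\eqref{eq:excess}
the last condition in the definition of optimality can be written in either of the forms
\begin{equation}\label{eq:opt}
 \langle h,h\rangle\ge q(n,s)-\eps^2\qquad\text{and}\qquad D\le\sigma n-Ms+\eps^2\,.
\end{equation}

Let $\cF$ be the family of $\eps$-tight sets. Adapting the terminology of~\cite{LPR3}, we
call the graph on $\cF$ in which disjoint sets are adjacent the \emph{fortress}. It is
triangle-free, because $3(s-\eps)>n$. For $X\in\cF$ and $v\in V$ set
\begin{align*}
 \cN(X)&=\{Y\in\cF\colon X\cap Y=\vn\}\,,\\
 \cN^*(X)&=\{Z\in\cF\colon \cN(X)\cap\cN(Z)=\vn\}\,,\\
 \cS_v&=\{Y\in\cF\colon v\in Y\}\,.
\end{align*}
In every triangle-free graph on $\cF$ that contains the fortress, the neighbourhood of $X$
contains $\cN(X)$ and is contained in $\cN^*(X)$. The following two lemmas provide a
weighting for which both of these sets have weight about $\sigma$.

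\begin{lemma}\label{lem:minimax}
The family $\cF$ is nonempty, and there is a weighting $\pi$ of the fortress with
$\pi(\cF)=M$ such that
\begin{enumerate}[label=\alabel]
\item\label{it:Ma} $\pi(\cN(X))\ge\sigma-O(\eps)$ for every $X\in\cF$;
\item\label{it:Mb} $\pi(\cS_v)+\df(v)\ge\sigma-O(\eps)$ for every $v\in V$;
\item\label{it:Mc} $\sum_{v\in B}h(v)\bigl(\pi(\cS_v)+\df(v)\bigr)\le\sigma h(B)+O(\eps)$
 for every $B\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:regular}
This weighting satisfies $\pi(\cN^*(X))\le\sigma+O(\sqrt\eps)$ for every $X\in\cF$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:minimax}}
Form a graph $G^+$ by adding to $G$, for every $Y\in\cF$, a new vertex $z_Y$ whose
neighbourhood is $Y$. The new vertices are mutually non-adjacent, so $G^+$ is triangle-free.
Denote its vertex set by $V^+$ and extend $h$ by $h(z_Y)=0$. The deficits of the old
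vertices do not change, and $\df(z_Y)=s-h(Y)\le\eps$. For $X\in\cF$ put
\[
 X^+=X\cup\{z_Y\colon Y\in\cN(X)\}\,.
\]

Let $\xi$ be any probability distribution on $V^+$ and set $r=\max_{X\in\cF}\xi(X^+)$, with
$r=0$ if $\cF$ is empty. We claim that $(G^+,h+\eps\xi,s+\eps r)$ is a configuration.
Indeed, let $J$ be independent in $G^+$ and put $X=J\cap V$. If $X\in\cF$, then
$J\subseteq X^+$ and $h(J)+\eps\xi(J)\le s+\eps r$. If $X\notin\cF$, then $h(J)<s-\eps$ and
$h(J)+\eps\xi(J)<s$.

This configuration has order $n+\eps$. Therefore Fact~\ref{fact:q} and~\eqref{eq:grad} give
\[
 \langle h,h\rangle+2\eps\langle h,\xi\rangle
 \le q(n+\eps,s+\eps r)
 =q(n,s)+2\eps(s-\sigma+Mr)+\eps^2q(1,r)\,.
\]
We have $r\in[0,1]$ and $\langle h,\xi\rangle=s-\sum_{z\in V^+}\xi(z)\df(z)$. Together with
the first inequality in~\eqref{eq:opt} this shows
\begin{equation}\label{eq:game}
 \sum_{z\in V^+}\xi(z)\df(z)+Mr\ge\sigma-C\eps
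\end{equation}
for a constant $C>0$ depending only on $k$.

If $\cF$ were empty, the choice $\xi=h/n$ would yield $D\ge\sigma n-Cn\eps$. For small
$\eps$ this contradicts the second inequality in~\eqref{eq:opt}, since $Ms\ge\zeta^2$. So
$\cF\ne\vn$.

Now consider the matrix $A$ with rows indexed by $V^+$, columns indexed by $\cF$, and entries
\[
 A(z,X)=\begin{cases}\df(z)+M&\text{if } z\in X^+,\\ \df(z)&\text{otherwise.}\end{cases}
\]
By~\eqref{eq:game}, every convex combination of its rows has an entry that is at least
$\sigma-C\eps$. Von Neumann's minimax theorem therefore provides a convex combination of its
columns all of whose entries are at least $\sigma-C\eps$. Multiplying the coefficients by
$M$ we get a weighting $\pi$ with $\pi(\cF)=M$ and
\[
 \df(z)+\pi(\{X\in\cF\colon z\in X^+\})\ge\sigma-C\eps\quad\text{for all } z\in V^+\,.
\]
For $z=z_Y$ the set on the left is $\cN(Y)$, which proves~\ref{it:Ma}. For $z=v\in V$ it is
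$\cS_v$, which proves~\ref{it:Mb}. Finally,~\eqref{eq:opt} yields
\[
 \sum_{v\in V}h(v)\bigl(\pi(\cS_v)+\df(v)-\sigma\bigr)
 =\sum_{X\in\cF}\pi(X)h(X)+D-\sigma n\le Ms+D-\sigma n\le\eps^2\,.
\]
The vertices outside a given set $B$ contribute at least $-Cn\eps$ to the left side,
and~\ref{it:Mc} follows. \qed

\subsection{Proof of Lemma~\ref{lem:regular}}
Fix $X\in\cF$. By Lemma~\ref{lem:minimax}\ref{it:Ma} we have $\pi(\cN(X))>0$, so we can
define
\[
 p_v=\frac{\pi(\cS_v\cap\cN(X))}{\pi(\cN(X))}\qquad(v\in V)\,.
\]
We would like to apply Lemma~\ref{lem:hajnal} to all members of $\cN(X)$, but its error term
grows with the number of sets. So we use a sample instead.

Let $m=\lceil\eps^{-1/2}\rceil$ and choose $Y_1,\dots,Y_m\in\cN(X)$ independently at random,
with probabilities proportional to $\pi$. Let $B$ be their intersection and $U$ their union.
A vertex $v$ lies in $B$ with probability $p_v^m$ and outside $U$ with probability
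$(1-p_v)^m$. Since $p^m(1-p)\le1/m$ for all $p\in[0,1]$, linearity of expectation shows that
for some outcome
\begin{equation}\label{eq:sample}
 \sum_{v\in B}h(v)(1-p_v)+\sum_{v\in V\sm U}h(v)p_v\le\frac{2n}{m}=O(\sqrt\eps)\,.
\end{equation}
Fix such an outcome. As $X$ is disjoint from $U$, Lemma~\ref{lem:hajnal}\ref{it:Hb} gives
\begin{equation}\label{eq:B}
 h(B)\ge1-O(\sqrt\eps)\,.
\end{equation}

\begin{claim}\label{clm:BZ}
Every $Z\in\cN^*(X)$ satisfies $h(B\cap Z)\ge\lambda-O(\sqrt\eps)$.
\end{claim}

\begin{proof}
For $v\in Z$ the three families $\cS_v$, $\cN(Z)$, and $\cN(X)\sm\cS_v$ are mutually
disjoint. Hence, by Lemma~\ref{lem:minimax}\ref{it:Ma},
\[
 \pi(\cS_v)\le M-\pi(\cN(Z))-(1-p_v)\pi(\cN(X))\le M-2\sigma+Mp_v+O(\eps)\,.
\]
In view of Lemma~\ref{lem:minimax}\ref{it:Mb} and $3\sigma-M=\lambda$ this implies
\[
 \df(v)\ge\lambda-Mp_v-O(\eps)\,.
\]
Multiply by $h(v)$ and sum over $v\in Z\sm U$. All deficits are nonnegative,
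so~\eqref{eq:sample} yields
\[
 D\ge\lambda\,h(Z\sm U)-O(\sqrt\eps)\,.
\]
On the other hand, optimality and $\kappa\ge0$ give $D\le t\lambda+\eps^2$. Dividing by
$\lambda\ge\zeta$ we obtain $h(Z\sm U)\le t+O(\sqrt\eps)$, and by
Lemma~\ref{lem:hajnal}\ref{it:Ha} also $h(B\sm Z)\le t+O(\sqrt\eps)$. The claim now follows
from~\eqref{eq:B} and $1-t=\lambda$.
\end{proof}

Next we count incidences between $B$ and $\cF$. By Lemma~\ref{lem:minimax}\ref{it:Mc},
\[
 \sum_{Z\in\cF}\pi(Z)h(B\cap Z)=\sum_{v\in B}h(v)\pi(\cS_v)\le\sigma h(B)+O(\eps)\,.
\]
By~\eqref{eq:sample}, the sets $Z\in\cN(X)$ contribute
\[
 \pi(\cN(X))\sum_{v\in B}h(v)p_v\ge\pi(\cN(X))h(B)-O(\sqrt\eps)
\]
to the left side. To the sets $Z\in\cN^*(X)\sm\cN(X)$ we apply Claim~\ref{clm:BZ}.
Altogether,
\[
 h(B)\bigl(\pi(\cN(X))-\sigma\bigr)+\lambda\,\pi\bigl(\cN^*(X)\sm\cN(X)\bigr)
 \le O(\sqrt\eps)\,.
\]
The first summand is at least $-O(\eps)$ by Lemma~\ref{lem:minimax}\ref{it:Ma}, and the
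second is nonnegative. So each of them is at most $O(\sqrt\eps)$. Since $h(B)\ge1/2$ and
$\lambda\ge\zeta$, we conclude that $\pi(\cN(X))\le\sigma+O(\sqrt\eps)$ and
$\pi(\cN^*(X)\sm\cN(X))=O(\sqrt\eps)$. Adding these estimates proves the lemma. \qed

\section{Proofs of the main results}\label{sec:proofs}

We begin with the weighted form of Andr\'asfai's conjecture.

\begin{prop}\label{prop:kappa}
For every $k\ge2$ we have $\kappa=0$. Consequently, every configuration $(G,h,s)$ of order
$n$ satisfies $\langle h,h\rangle\le2g_k(n,s)$.
\end{prop}

\begin{proof}
Assume $\kappa>0$, put $\zeta=\kappa/2$, and let $\eps>0$ be sufficiently small in terms of
$k$ and~$\zeta$. By the minimality of $\kappa$ there is a configuration with $t+\lambda=1$
and $t\lambda-D\ge\kappa-\eps^2\ge\zeta$. It satisfies $t,\lambda\ge t\lambda\ge\zeta$, so it
is $(\zeta,\eps)$-optimal.

Extend its fortress to a maximal triangle-free graph $F$ on the same vertex set $\cF$. Since
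$\cN(X)\subseteq N_F(X)\subseteq\cN^*(X)$, the Lemmas~\ref{lem:minimax}
and~\ref{lem:regular} provide a weighting $\pi$ of $F$ with total weight $M$ and
\[
 |\pi(N_F(X))-\sigma|=O(\sqrt\eps)\quad\text{for every } X\in\cF\,.
\]
Because of $\sigma-M/3=\lambda/3\ge\zeta/3$, Lemma~\ref{lem:BT} applies to $F$ and $\pi$. It
yields a positive integer $\ell$ such that
\begin{equation}\label{eq:ell}
 \Bigl|\frac{\ell}{3\ell-1}M-\sigma\Bigr|=O(\sqrt\eps)\,.
\end{equation}
If $\ell\le k-1$, then~\eqref{eq:sM} gives
\[
 \frac{\ell}{3\ell-1}M-\sigma\ge\frac{k-1}{3k-4}M-\sigma=\frac{\kappa}{3k-4}
 =\frac{2\zeta}{3k-4}\,.
\]
If $\ell\ge k$, then~\eqref{eq:sM} and $\kappa\le t\lambda+\eps^2=\lambda-\lambda^2+\eps^2$
give
\[
 \sigma-\frac{\ell}{3\ell-1}M\ge\sigma-\frac{k}{3k-1}M=\frac{\lambda-\kappa}{3k-1}
 \ge\frac{\zeta^2-\eps^2}{3k-1}\,.
\]
For small $\eps$ both estimates contradict~\eqref{eq:ell}. Thus $\kappa=0$, and the second
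assertion is Fact~\ref{fact:q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Giving every vertex the weight $1$, we infer from Proposition~\ref{prop:kappa} that
$\ex(n,s)\le g_\ell(n,s)$ for all $\ell\ge2$. This also holds for $\ell=1$, because $s<n/2$
implies $g_1(n,s)=s(n-s)\ge ns/2$. On the other hand, $\ex(n,s)\ge g_k(n,s)$ by
Fact~\ref{fact:lower}.
\end{proof}

Now that $\kappa=0$ is known, extremal graphs are exact optimisers, and we can let $\eps$
tend to zero in the results of Section~\ref{sec:fort}. This produces a direction in which
weight can be removed without destroying extremality.

\begin{lemma}\label{lem:beta}
Let $k\ge2$, and let $(G,h,s)$ be a configuration with $t,\lambda>0$ and $D=t\lambda$. Then
$G=(V,E)$ has a weighting $\beta$ such that
\begin{enumerate}[label=\rmlabel]
\item\label{it:b1} $\beta(V)=3k-4$;
\item\label{it:b2} if $\beta(v)>0$, then $h(v)>0$ and $\df(v)=0$;
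\item\label{it:b3} $\beta(Y)=k-1$ for every tight set $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scaling $h$ and $s$ we may assume $t+\lambda=1$. With $\zeta=\min\{t,\lambda\}$ the
configuration is then $(\zeta,\eps)$-optimal for every $\eps>0$, and we have
$\sigma=(k-1)\lambda$ and $M=(3k-4)\lambda$. As $G$ is finite, for all small $\eps$ the family
$\cF$ consists exactly of the tight sets. Let $\pi$ be a limit point, as $\eps\to0$, of the
weightings given by Lemma~\ref{lem:minimax}. Then $\pi(\cF)=M$. By
Lemma~\ref{lem:minimax}\ref{it:Ma} and Lemma~\ref{lem:regular},
\begin{equation}\label{eq:exact}
 \pi(\cN(X))=\pi(\cN^*(X))=\sigma\quad\text{for every } X\in\cF\,,
\end{equation}
and by Lemma~\ref{lem:minimax}\ref{it:Mc} applied to singletons,
\begin{equation}\label{eq:exact2}
 \pi(\cS_v)+\df(v)\le\sigma\quad\text{whenever } h(v)>0\,.
\end{equation}

Let $X\in\cF$. The family $\cN(X)$ is nonempty by~\eqref{eq:exact}, and
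Lemma~\ref{lem:hajnal}\ref{it:Hb} with $\eps=0$ shows that the intersection of its members
has weight at least $1$. Pick a vertex $b_X$ of positive weight in this intersection. Then
$\cN(X)\subseteq\cS_{b_X}$, so~\eqref{eq:exact} and~\eqref{eq:exact2} force $\df(b_X)=0$. In
other words, $N(b_X)$ is tight. The weighting
\[
 \beta(v)=\lambda^{-1}\pi(\{X\in\cF\colon b_X=v\})
\]
therefore satisfies~\ref{it:b1} and~\ref{it:b2}. In view of~\eqref{eq:exact},
property~\ref{it:b3} will follow once we know that
\[
 \cN(Y)\subseteq\{X\in\cF\colon b_X\in Y\}\subseteq\cN^*(Y)
 \quad\text{for every } Y\in\cF\,.
\]

The first inclusion holds by the choice of $b_X$. For the second, suppose
$X\in\cF\sm\cN^*(Y)$ and take $Z\in\cN(X)\cap\cN(Y)$. As $b_X$ belongs to the independent set
$Z$, the tight set $N(b_X)$ is disjoint from $Z$. Thus both $N(b_X)$ and $Y$ are members of
$\cN(Z)$, and both contain $b_Z$. So $b_X$ has a neighbour in the independent set $Y$, whence
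$b_X\notin Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
The members of $\cG^n_k(s)\cup\cH^n_k(s)$ are extremal by Fact~\ref{fact:lower} and
Theorem~\ref{thm:main}. Conversely, let $G=(V,E)$ be extremal for $(n,s)$, so that
$e(G)=g_k(n,s)$. Adding an edge does not increase the independence number, and hence $G$ is
maximal triangle-free.

Let $t>0$ and $\lambda\ge0$ be the numbers associated with $n$ and $s$. For
$\rho\in[0,\lambda]$ put
\[
 n_\rho=(3k-1)t+(3k-4)\rho\quad\text{and}\quad s_\rho=kt+(k-1)\rho\,.
\]
By~\eqref{eq:ns}, the numbers associated with $n_\rho$ and $s_\rho$ are $t$ and $\rho$. Let
$K$ be the set of all pairs $(h,\rho)\in[0,1]^V\times[0,\lambda]$ such that
\begin{enumerate}[label=(K\arabic*)]
\item\label{it:K1} $(G,h,s_\rho)$ is a configuration of order $n_\rho$ with total deficit
 $t\rho$;
\item\label{it:K2} $(1-h(v))\bigl(s_\rho-h(N(v))\bigr)=0$ for every $v\in V$.
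\end{enumerate}
These conditions are closed, so $K$ is compact. By~\eqref{eq:excess} it contains the pair
formed by the constant weighting $1$ and $\rho=\lambda$. Choose $(h,\rho)\in K$ with $\rho$
minimal.

We contend that $\rho=0$. Otherwise, let $\beta$ be given by Lemma~\ref{lem:beta} applied to
$(G,h,s_\rho)$, and for a small $\tau>0$ set
\[
 h'=h-\tau\beta\quad\text{and}\quad\rho'=\rho-\tau\,.
\]
By~\ref{it:b2} we have $h'\in[0,1]^V$, and by~\ref{it:b1} we have $h'(V)=n_{\rho'}$.
By~\ref{it:b3}, every tight set $Y$ of $(G,h,s_\rho)$ satisfies $h'(Y)=s_{\rho'}$. The other
independent sets have $h'$-weight less than $s_{\rho'}$ if $\tau$ is small enough. So
$(G,h',s_{\rho'})$ is a configuration of order $n_{\rho'}$ in which all previously tight sets
are still tight.

In particular, vertices of deficit zero keep this property. If $h'(v)<1$, then $h(v)<1$ or
$\beta(v)>0$, and in both cases $v$ had deficit zero. Hence $(h',\rho')$
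satisfies~\ref{it:K2}. Furthermore, the vertices in the support of $\beta$ have tight
neighbourhoods, so
\[
 \langle\beta,h\rangle=(3k-4)s_\rho\quad\text{and}\quad
 \langle\beta,\beta\rangle=(3k-4)(k-1)\,.
\]
Therefore the new total deficit is
\[
 n_{\rho'}s_{\rho'}-\langle h',h'\rangle
 =n_\rho s_\rho-\langle h,h\rangle-\tau\bigl((k-1)n_\rho-(3k-4)s_\rho\bigr)
 =t\rho-\tau t=t\rho'\,.
\]
Thus~\ref{it:K1} holds as well, and $(h',\rho')\in K$ contradicts the minimality of $\rho$.

We have shown that $\rho=0$. So the total deficit of $(G,h,s_0)$ vanishes, and every vertex
of positive weight has deficit zero. By~\ref{it:K2} the same is true for the vertices of
weight zero. In other words,
\[
 h(V)=(3k-1)t\quad\text{and}\quad h(N(v))=kt\quad\text{for every } v\in V\,.
\]
Since $t>0$, Lemma~\ref{lem:BT} shows that $G$ is a blow-up of an Andr\'asfai or Vega graph
whose rank $\ell$ satisfies $\ell/(3\ell-1)=k/(3k-1)$, that is, $\ell=k$. By
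Lemma~\ref{lem:LPR}, the graph $G$ is isomorphic to a member of
$\cG^n_k(s)\cup\cH^n_k(s)$.
\end{proof}

\end{document}
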